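\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\tp}{\tilde p}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\MO}{\mathrm{MO}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
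\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\begin{document}
\title{Wood complexes, the cokernel of $J$, and the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using finite complexes with even cells, we show that an element of the $p$-primary $k$-stem of Adams filtration at least $k/(2p^2-2)+O(\log k)$ lies in the subgroup generated by the image of $J$ and, when $p=2$, the $\mu$-family. The slope is that of $v_2$. At the prime $2$ it is $1/6$, where the best previous slope was $1/4$, and for $p\ge5$ the $\beta$-family shows that it cannot be lowered. As an application, we prove that the inertia group of a closed $m$-manifold of connectivity at least $m/3+O(\log m)$ lies in $\mathrm{bP}_{m+1}$. Up to the logarithmic term this covers the whole metastable range, and it improves on the ratio $5/12$ of Burklund--Hahn--Senger.
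\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Adams spectral sequence of the sphere vanishes in positive stems above a line of slope $1/(2p-2)$, and the classes that survive near this line are $v_1$-periodic. They make up the subgroup $\cJ_k\subset\pi_k\Sph_{(p)}$ generated by the image of $J$ and, when $p=2$, by Adams' $\mu$-family \cite{adamsj}. The next periodic families are governed by $v_2$, which has Adams filtration $1$ and degree $|v_2|=2p^2-2$. One therefore expects that nothing else survives far above a line of slope $1/|v_2|$.

This cannot be read off from the $E_2$-page. The region between the two lines contains non-nilpotent classes, such as $g$ at $p=2$ and $b_0$ at odd primes. It also contains long $v_0$-towers, which are joined by differentials of unbounded length. We show that the expectation is nevertheless correct, up to a logarithmic error.

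\subsubsection*{Vanishing lines for the cokernel of $J$}
Following Burklund--Hahn--Senger \cite{bhs}, we let $\Gamma_p(k)$ be the largest Adams filtration of an element of $\pi_k\Sph_{(p)}$ outside $\cJ_k$, or $0$ if there is none. Davis--Mahowald \cite{dm} used $\mathrm{bo}$-resolutions to prove that $\Gamma_2(k)\le\frac3{10}k+O(\log k)$. For $p\ge5$, Gonz\'alez \cite{gonzalez} proved that
\begin{equation}\label{eq:gonzalez}
\Gamma_p(k)\le\frac{(2p-1)k}{(2p-2)(p^2-p-1)}+O(\log k),
\end{equation}
with an implied constant independent of $p$. The best asymptotic bound we know of is due to Burklund \cite[Appendix B]{bhs}, who used the nilpotence theorem to show that
\begin{equation}\label{eq:burklund}
\Gamma_p(k)\le\frac{2p-1}{2p-2}\cdot\frac{k}{|v_2|}+o(k).
\end{equation}
We remove the factor $\frac{2p-1}{2p-2}$ and replace $o(k)$ by $O(\log k)$.

\subsubsection*{Wood complexes}
Wood's equivalence $\mathrm{ko}\otimes C(\eta)\simeq\mathrm{ku}$ trades $\Ext$ over $\cA(1)$ for $\Ext$ over an exterior algebra, at the price of a finite complex of type zero. In his study of chromatic defect, Carrick \cite{carrick} makes the same trade for every $\cA(n)$. He uses finite even complexes that are free over $\cP(n-1)$, and deduces analogues of Wood's theorem for a large class of fp spectra.

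The sphere satisfies no such analogue, but the complexes are useful for it all the same. Since they have type zero, the thick subcategory theorem carries vanishing lines from them back to the sphere, up to differentials of bounded length. Since they have nonzero Euler characteristic, their trace carries vanishing statements back to the sphere, up to a bounded power of $p$. The first property disposes of $g$ and $b_0$. The second, combined with Brown--Gitler spectra, controls the towers.

\subsubsection*{Highly connected manifolds}
Stolz \cite{stolz} showed that homotopy spheres bounding highly connected manifolds have large Adams filtration, so that bounds on $\Gamma_p$ restrict them. Burklund--Hahn--Senger sharpened his filtration estimate to settle questions of Wall \cite{bhs}. In \cite{inertia} they proved that, for $\lambda>5/12$ and $m$ large, the inertia group of a $\lfloor\lambda m\rfloor$-connected closed $m$-manifold lies in $\mathrm{bP}_{m+1}$. The metastable range extends down to $\lambda=1/3$. With the slope $1/6$, Stolz's original estimate reaches this value.

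\subsection{Main results and outline of the paper}

\subsubsection*{Section 2}
We work in $\F_p$-synthetic spectra, and we let $L$ be the localization of the synthetic sphere that retains $v_0$- and $v_1$-periodicity. A Wood complex shows that the fiber of the localization map has a vanishing line of slope $1/|v_2|$, up to $\tau$-torsion of bounded exponent (\ref{prop:fiberline}). The bound is uniform over all Moore spectra of coefficients.

\subsubsection*{Section 3}
We let $\Fil^s\pi_k\Sph$ denote the subgroup of elements of Adams filtration at least $s$. We bound the orders of the elements above a line of slope $1/|v_2|$.

\begin{theorem}[\ref{thm:orders}]
For each prime $p$ there is a constant $c$ such that $p^j\cdot\Fil^s\pi_k\Sph_{(p)}=0$ whenever $k\ge1$, $s\ge k/|v_2|+c$ and $j\ge2\log_pk+c$.
\end{theorem}

The proof takes the trace of a Brown--Gitler spectrum of Euler characteristic $p^n$. After $v_1$-localization, this spectrum has a two-step resolution by complex-orientable objects through a range of size about $p^{n}$.

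\subsubsection*{Section 4}
The theorems of Miller and Mahowald on the Moore spectrum imply that a $\mathrm K(1)$-locally trivial element above the line is divisible by $p$, with a bounded loss of filtration. Dividing $O(\log k)$ times gives our main result.

\begin{theorem}[\ref{thm:main}, \ref{prop:sharp}]
For each prime $p$ there is a constant $C_p$ such that, for all $k\ge2$,
\[\Gamma_p(k)\le\frac{k}{2p^2-2}+C_p\log k.\]
If $p\ge5$, then $\Gamma_p(k)>k/(2p^2-2)$ for infinitely many $k$.
\end{theorem}

\subsubsection*{Section 5}
We let $\MO\langle k\rangle$ be the Thom spectrum over the $(k-1)$-connected cover $\BO\langle k\rangle$ of $\BO$.

\begin{theorem}[\ref{thm:kernel}, \ref{cor:manifolds}]
There is a constant $C$ such that the following hold whenever $2\le k\le m\le3k-C\log k$.
\begin{enumerate}
\item The kernel of $\pi_m\Sph\to\pi_m\MO\langle k\rangle$ is the image of $J$.
\item A homotopy $m$-sphere that bounds a $(k-1)$-connected manifold also bounds a parallelizable manifold.
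\item The inertia group of a closed $(k-1)$-connected $m$-manifold lies in $\mathrm{bP}_{m+1}$. In particular, it is trivial when $m$ is even.
\end{enumerate}
\end{theorem}

\subsection{Some slopes and questions}
The slopes discussed above compare as follows.
\[
\begin{array}{l|ccc}
&p=2&p=3&p=5\\\hline
\text{vanishing line on the $E_2$-page}&1/2&1/4&1/8\\
\text{Burklund's bound (\ref{eq:burklund})}&1/4&5/64&3/128\\
\text{Theorem \ref{thm:main}}&1/6&1/16&1/48
\end{array}
\]
We prove optimality only for $p\ge5$. Our constants come from the thick subcategory theorem and are not explicit, so the earlier explicit bounds remain the ones to use in a given dimension.

\begin{question}
Is $\Gamma_p(k)-k/|v_2|$ bounded above?
\end{question}

\begin{question}
For which $\lambda>3$ is the kernel of $\pi_m\Sph\to\pi_m\MO\langle k\rangle$ equal to the image of $J$ for all large $k$ and all $k\le m\le\lambda k$?
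\end{question}

\section{Wood complexes and vanishing lines}\label{sec:2}

In this section, we compare the synthetic sphere with its $v_1$-localization above a line of slope $1/|v_2|$. Until Section \ref{sec:5}, everything is localized at a prime $p$, homology has coefficients in $\F_p$, and $q=2p-2$. We write $\ell$ for the $p$-complete connective Adams summand, which is $\mathrm{ku}^\wedge_2$ when $p=2$.

\subsection{Synthetic spectra}
Let $\Syn$ be Pstr\k{a}gowski's category of $\F_p$-synthetic spectra, with unit $\one$. We index by stem and filtration. Thus $\nu\Sph^k=\Sigma^{k,0}\one$, the categorical suspension is $\Sigma=\Sigma^{1,-1}$, and $\tau\in\pi_{0,-1}\one$. We use the following facts from \cite[Section 4]{piotr} and \cite[Section 9 and Appendix A]{bhs}.
\begin{enumerate}
\item The functor $\nu$ from spectra to $\Syn$ is additive and symmetric monoidal, and $\tau^{-1}\nu X\simeq X$. It sends finite spectra to compact objects, and it preserves cofiber sequences that are short exact on homology.
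\item Modules over $\one/\tau$ form Hovey's stable category of $\cA_*$-comodules. The module $\nu X/\tau$ corresponds to $H_*X$, so that $\pi_{k,s}(\nu X/\tau)=\Ext_{\cA_*}^{s,k+s}(\F_p,H_*X)$.
\item If $X$ is bounded below and $p$-complete, then $\nu X$ is $\tau$-complete, and its $\tau$-Bockstein spectral sequence is the Adams spectral sequence.
\item For $k>0$, the image of $\pi_{k,s}\one\to\pi_k\Sph$ is $\Fil^s\pi_k\Sph$, and $\pi_{k,s}\one=0$ for $s\gg0$.
\item There is a class $\tp\in\pi_{0,1}\one$ with $\tau\tp=p$ and $\one/\tp\simeq\nu(\Sph/p)$.
\end{enumerate}

\begin{definition}
Let $e>0$. A synthetic spectrum $Y$ is \emph{$(e,N)$-connective} if $\pi_{k,s}Y=0$ whenever $k-es<N$. It is \emph{$e$-bounded} if it is $(e,N)$-connective for some $N$.
\end{definition}

Thus $e$-bounded objects have a vanishing line of slope $1/e$. The $(e,N)$-connective objects are closed under extensions and filtered colimits, and $\Sigma^{k,s}$ adds $k-es$ to $N$. A comodule concentrated in degrees $\ge c$ is filtered by degree with trivial quotients. Tensoring a $\one/\tau$-module with such a comodule therefore adds $c$ to $N$.

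\begin{notation}
We let $\cA(n)_*$ and $\cE(n)_*$ be the usual quotient Hopf algebras of $\cA_*$, the latter being dual to the exterior algebra on $Q_0,\dots,Q_n$. We set $D_n=\cA_*\square_{\cA(n)_*}\F_p$. The quotient $\overline D_n=D_n/\F_p$ is concentrated in degrees $\ge qp^n$. Tensor products with comodules are taken over $\one/\tau$.
\end{notation}

\begin{lemma}\label{lem:descent}
Let $0<e<qp^n-1$, and let $Y$ be a $\one/\tau$-module such that $D_n\otimes Y$ is $(e,N)$-connective. Suppose that either
\begin{enumerate}
\item[(a)] $\pi_{k,s}Y=0$ for $k+s\ll0$, or
\item[(b)] $Y$ is $e$-bounded.
\end{enumerate}
Then $Y$ is $(e,N)$-connective.
\end{lemma}

\begin{proof}
Set $Y_i=(\Sigma^{-1}\overline D_n)^{\otimes i}\otimes Y$, so that there are cofiber sequences $Y_{i+1}\to Y_i\to D_n\otimes Y_i$. Tensoring with $\Sigma^{-1}\overline D_n$ raises $(e,N)$-connectivity by $qp^n-1-e>0$. Hence each $D_n\otimes Y_i$ is $(e,N)$-connective, and $\pi_{k,s}Y_i\to\pi_{k,s}Y$ is onto when $k-es<N$. The same operation raises a lower bound on $k+s$ by $qp^n$. Under either hypothesis, a given group $\pi_{k,s}Y_i$ therefore vanishes for $i\gg0$.
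\end{proof}

\subsection{Wood complexes}
An $\cA(n)$-module concentrated in even degrees is the same thing as a module over $\cP(n-1)=\cA(n)/\!/\cE(n)$ concentrated in even degrees. The following is proved in \cite[Section 3.3]{carrick}, using the idempotents of Jeff Smith \cite[Appendix C]{ravorange}.

\begin{theorem}[Carrick]\label{thm:wood}
There is a nonzero finite spectrum $F$, with cells in even nonnegative dimensions, such that $H^*F$ is free over $\cP(1)$.
\end{theorem}

We fix such an $F$ and call it a \emph{Wood complex}. Its Euler characteristic $\chi(F)$ is positive, and $H^*F$ is also free over $\cP(0)$. For $n=1,2$ we thus have an isomorphism of $\cA(n)_*$-comodules $H_*F\cong(\cA(n)_*\square_{\cE(n)_*}\F_p)\otimes U_n$, where $U_n$ is a finite-dimensional vector space in nonnegative degrees. Coinducing gives the algebraic Wood equivalences
\begin{equation}\label{eq:wood}
D_n\otimes H_*F\cong(\cA_*\square_{\cE(n)_*}\F_p)\otimes U_n\qquad(n=1,2).
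\end{equation}
For $n=1$, the right hand side is $H_*\ell\otimes U_1$.

\subsection{The \texorpdfstring{$v_1$}{v1}-localization}
Let $d=4$ if $p=2$ and $d=1$ otherwise. Adams' self-map of $\Sph/p$ has Adams filtration $d$, so it lifts to a map
\[v:\Sigma^{qd,d}\one/\tp\to\one/\tp.\]
This map induces multiplication by $v_1^d$ on $\pi_{*,*}(\nu\ell/\tp)=\F_p[\tau,v_1]$. We let $V$ be its cofiber.

\begin{theorem}[Adams, Mahowald, Miller, Miller--Wilkerson]\label{thm:moore}\hfill
\begin{enumerate}
\item $V$ is $e$-bounded for some $e>q$.
\item Inverting $\tau$ in $v^{-1}\one/\tp$ gives $L_{\mathrm K(1)}\Sph/p$.
\item There is an $r$ such that $\tau^r$ kills all $\tau$-power torsion in $\pi_{*,*}(v^{-1}\one/\tp)$.
\end{enumerate}
\end{theorem}

Part (1) is the periodicity theorem for the Adams $E_2$-page \cite{adamsper,mw}, together with the $\tau$-completeness of $V$. Part (2) is the telescope conjecture at height one. Part (3) says that the localized Adams spectral sequence of $\Sph/p$ collapses at a finite page. Parts (2) and (3) are due to Miller \cite{miller} at odd primes and to Mahowald \cite{mahowaldbo,mahowaldj} at $p=2$. For a proof at $p=2$ in synthetic terms, see the banded vanishing lines of \cite[Sections 13--15]{bhs}.

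\begin{definition}
Let $Z\to\one\to L$ be the cofiber sequence of the finite localization of $\Syn$ away from $V$. Thus $Z$ lies in the localizing tensor ideal generated by $V$, and $L\otimes V=0$.
\end{definition}

Localizations of this kind were studied by Palmieri \cite{palmieri} for comodules over the Steenrod algebra, and by Krause \cite{krause} in the motivic setting.

\begin{lemma}\label{lem:telescope}
There is an equivalence $L/\tp\simeq v^{-1}\one/\tp$ under $\one/\tp$.
\end{lemma}

\begin{proof}
The fiber of $\one/\tp\to v^{-1}\one/\tp$ is built from shifts of $V$, so it is killed by $L$. It remains to see that $V\otimes v^{-1}\one/\tp=0$. The endomorphism object of $V/\tp$ is built from finitely many shifts of $V$, so it is $e$-bounded for some $e>q$. It follows that $V\otimes v$ is nilpotent.
\end{proof}

\begin{notation}
For $a\ge1$, we let $M_a=\fib(\tp^a:\one\to\Sigma^{0,-a}\one)$.
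\end{notation}

The object $M_a$ has a finite filtration with quotients $\Sigma^{-1,-i}\one/\tp$ for $0\le i<a$. Likewise, $M_a/\tau^b$ has a finite filtration with quotients $\Sigma^{-1,-i}\one/(\tau,\tp)$ for various $i\ge0$. This gives the following, in which the conclusions do not depend on $a$ or $b$.

\begin{lemma}\label{lem:uniform}
If $Y/\tp$ is $(e,N)$-connective, then $Y\otimes M_a$ is $(e,N-1)$-connective. If $Y/(\tau,\tp)$ is $(e,N)$-connective, then $Y\otimes M_a/\tau^b$ is $(e,N-1)$-connective.
\end{lemma}

\begin{lemma}\label{lem:woodline}
The object $Z\otimes\nu F/\tp$ is $|v_2|$-bounded.
\end{lemma}

\begin{proof}
By (\ref{eq:wood}) and a change of rings, the homotopy of $D_2\otimes\nu F/(\tau,\tp)$ is $U_2\otimes\F_p[v_1,v_2]$. The map $v$ acts on the second factor linearly over $\F_p[v_1,v_2]$. For degree reasons it is multiplication by a scalar multiple of $v_1^d$, and restriction to $\cE(1)$ shows that the scalar is nonzero. The homotopy of $D_2\otimes(\nu F\otimes V/\tau)$ is therefore $U_2\otimes\F_p[v_1,v_2]/v_1^d$, so this object is $|v_2|$-bounded. Since $|v_2|<qp^2-1$, Lemma \ref{lem:descent}(a) shows that $\nu F\otimes V/\tau$ is $|v_2|$-bounded. By $\tau$-completeness, so is $\nu F\otimes V$.

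The cofiber of $v$ on $Z\otimes\nu F/\tp$ is $Z\otimes\nu F\otimes V\simeq\nu F\otimes V$. Hence $v$ is injective on $\pi_{k,s}(Z\otimes\nu F/\tp)$ whenever $k-|v_2|s$ is sufficiently negative. Multiplication by $v$ lowers $k-|v_2|s$, so all powers of $v$ are injective there. By Lemma \ref{lem:telescope}, every class is killed by a power of $v$. These groups therefore vanish.
\end{proof}

We now remove $F$. The argument is that of Hopkins--Palmieri--Smith \cite{hps} on the genericity of vanishing lines, in the synthetic form of \cite[Section 11]{bhs}.

\begin{proposition}\label{prop:fiberline}
There is a constant $c_0$ such that, for all $a,b\ge1$ and all $s\ge k/|v_2|+c_0$, the groups $\pi_{k,s}(Z\otimes M_a)$ and $\pi_{k,s}(Z\otimes M_a/\tau^b)$ are killed by $\tau^{c_0}$.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the class of compact synthetic spectra $Y$ for which there is a $c$ such that $\tau^c$ kills $\pi_{k,s}(Z\otimes Y\otimes M_a)$ for all $a$ and all $s\ge k/|v_2|+c$. This class is thick. It contains every compact $Y$ with $\tau^{-1}Y=0$, because some power of $\tau$ is null on such a $Y$.

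For a map $f$ of finite spectra, $\cofib(\nu f)\to\nu(\cofib f)$ is a map of compact objects that becomes an equivalence after inverting $\tau$. Hence the finite spectra $X$ with $\nu X\in\mathcal T$ form a thick subcategory. It contains $F$ by Lemmas \ref{lem:woodline} and \ref{lem:uniform}. Since $F$ has type zero, it contains $\Sph$ by the thick subcategory theorem \cite{hs}.

This proves the claim for $M_a$. The object $M_a/\tau^b$ is an extension of $\Sigma^{1,-b-1}M_a$ by $M_a$. The claim for it follows after enlarging the constant, independently of $b$.
\end{proof}

\section{Brown--Gitler spectra and orders of elements}\label{sec:3}

In this section, we show that elements above a line of slope $1/|v_2|$ have order at most polynomial in the stem. An Adams operation raises their $\BP$-based filtration to $2$, and the trace of a Brown--Gitler spectrum then kills them. The use of these spectra to approximate $\ell$ goes back to Mahowald's $\mathrm{bo}$-resolutions \cite{mahowaldbo}.

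\subsection{Margolis homology}
In terms of the conjugate Milnor generators,
\[H_*\ell=\begin{cases}\F_2[\zeta_1^2,\zeta_2^2,\zeta_3,\zeta_4,\dots]&p=2\\\F_p[\zeta_1,\zeta_2,\dots]\otimes E(\bar\tau_2,\bar\tau_3,\dots)&p>2.\end{cases}\]
For $p>2$ we set $t_i=\zeta_i$, and for $p=2$ we set $t_i=\zeta_i^2$ and $\bar\tau_i=\zeta_{i+1}$. Then $|t_i|=2(p^i-1)$, and the coaction sends $t_m$ to $\sum_it_i\otimes t_{m-i}^{p^i}$. The derivation $Q_1$ kills $t_i$ and sends $\bar\tau_{i+1}$ to $t_i^p$, up to sign. The Margolis homology is therefore
\[\Lambda:=H(\ell;Q_1)=\F_p[t_1,t_2,\dots]/(t_1^p,t_2^p,\dots).\]
We give $t_i$ and $\bar\tau_i$ weight $p^i$. The operation $Q_1$ preserves weight.

\begin{theorem}[Goerss--Jones--Mahowald \cite{gjm}]
For each $n\ge1$ there is a finite spectrum $B_n$ with a map $B_n\to\ell$ that identifies $H_*B_n$ with the span of the monomials of weight less than $p^{n+1}$.
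\end{theorem}

For $p>2$ these are Brown--Gitler spectra for $\ell$. For $p=2$, we tensor the Brown--Gitler spectrum for $\mathrm{ko}$ on the monomials of weight at most $2^{n+1}-4$ with $C(\eta)$, and use Wood's equivalence. We have
\[\Lambda_n:=H(B_n;Q_1)=\F_p[t_1,\dots,t_n]/(t_1^p,\dots,t_n^p),\qquad H(\ell/B_n;Q_1)=\Lambda/\Lambda_n.\]
The top degree of $\Lambda_n$ is $(p-1)\sum_{i\le n}|t_i|\le|t_{n+1}|$. Since $Q_1$ has odd degree, the Euler characteristic of $B_n$ is that of $\Lambda_n$, so
\begin{equation}\label{eq:euler}
\chi(B_n)=p^n.
\end{equation}

\begin{notation}
We set $\kappa=L\otimes\nu\ell/(\tau,\tp)$ and $\kappa_{*,*}Y=\pi_{*,*}(\kappa\otimes Y)$.
\end{notation}

The homotopy of $\nu\ell/\tp$ lies in even stems, so its $\nu\ell$-linear endomorphism $\nu\ell\otimes v$ is determined by its value on the unit. It is thus multiplication by $v_1^d$. Moreover $H_*(\ell/p)=\cA_*\square_{E(Q_1)_*}\F_p$. By Lemma \ref{lem:telescope}, $\kappa$ is coinduced from the object $v_1^{-1}\F_p$ of the stable category of $E(Q_1)_*$-comodules.

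Every $E(Q_1)_*$-comodule is a sum of trivial and free ones. The free ones tensor to zero with $v_1^{-1}\F_p$ and admit no nonzero maps to it. For any spectrum $X$, we deduce the following.
\begin{enumerate}
\item[(K1)] $\kappa\otimes\nu X$ is a sum of objects $\Sigma^{|x|,0}\kappa$, indexed by a basis $\{x\}$ of $H(X;Q_1)$. In particular $\kappa_{*,*}\nu X=H(X;Q_1)[v_1^{\pm1}]$, naturally in the comodule $H_*X$.
\item[(K2)] If $H(X;Q_1)$ lies in even degrees, then $[\nu X,\Sigma^{k,s}\kappa]=0$ for $k$ odd.
\end{enumerate}

In the presence of a Wood complex, $\kappa$ detects the intercept of a vanishing line of slope $1/q$.

\begin{lemma}\label{lem:margolis}
Let $Y$ be a synthetic spectrum. Suppose that $L\otimes Y/(\tau,\tp)$ has a finite filtration whose quotients are shifts of objects $L\otimes\nu X/(\tau,\tp)$ with $X$ bounded below. If $\kappa\otimes Y$ is $(q,N)$-connective, then so is $L\otimes\nu F\otimes Y/(\tau,\tp)$.
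\end{lemma}

\begin{proof}
Note that $q<qp-1$. Let $X$ be bounded below. By (\ref{eq:wood}), tensoring $\nu(F\otimes X)/(\tau,\tp)$ with $D_1$ gives $U_1\otimes H_*(\ell/p)\otimes H_*X$. This is $q$-bounded, because $H_*(\ell/p)$ has homotopy $\F_p[v_1]$. By Lemma \ref{lem:descent}(a), $\nu(F\otimes X)/(\tau,\tp)$ is $q$-bounded. So is its telescope along $v$, since $v$ preserves $k-qs$.

It follows that $L\otimes\nu F\otimes Y/(\tau,\tp)$ is $q$-bounded. By (\ref{eq:wood}) again, its tensor product with $D_1$ is $U_1\otimes(\kappa\otimes Y)$, which is $(q,N)$-connective. Lemma \ref{lem:descent}(b) finishes the proof.
\end{proof}

\subsection{A two-step resolution}
We fix $n\ge1$ and write $h=|t_{n+1}|$.

\begin{construction}
Let $\cK=\lim_i\,(L\otimes\nu\ell)/(\tau^i,\tp^i)$. This is a $\nu\ell$-module with $\cK/(\tau,\tp)\simeq\kappa$.

Let $\epsilon:H_*\ell\to\Sigma^h\F_p$ take the coefficient of the monomial $t_{n+1}$. It vanishes on $H_*B_n$ and on the image of $Q_1$. It is therefore adjoint to a map of $\cA_*$-comodules
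\[\partial:H_*(\ell/B_n)\to\Sigma^hH_*(\ell/p),\]
given by the coaction followed by $1\otimes\epsilon$. We claim that the composite
\[\nu(\ell/B_n)\to H_*(\ell/B_n)\xrightarrow{\partial}\Sigma^hH_*(\ell/p)\to\Sigma^{h,0}\kappa\]
lifts to $\Sigma^{h,0}\cK$. Indeed, the fibers in the tower defining $\cK$ have finite filtrations with quotients $\Sigma^{0,i}\kappa$. The obstructions thus lie in groups $[\nu(\ell/B_n),\Sigma^{h+1,*}\kappa]$, which vanish by (K2). We fix a lift
\[\phi:\nu(\ell/B_n)\to\Sigma^{h,0}\cK.\]
\end{construction}

The map $\nu\ell\to\cK$ becomes an equivalence after tensoring with $L/(\tau,\tp)$. In particular, $\kappa_{*,*}\cK=\Lambda[v_1^{\pm1}]$.

\begin{lemma}\label{lem:derivative}
The map $\kappa_{*,*}\phi$ is the $\F_p[v_1^{\pm1}]$-linear extension of
\[\partial/\partial t_{n+1}:\Lambda/\Lambda_n\to\Sigma^h\Lambda.\]
\end{lemma}

\begin{proof}
We compute modulo $\tau$, using $\kappa\otimes Y\simeq\kappa\otimes_{\one/\tau}Y/\tau$. Consider the $\one/\tau$-linear maps $H_*\ell\to\cK/\tau\to\kappa$. On $\pi_{*,*}(\kappa\otimes_{\one/\tau}-)$, the first map is an isomorphism. The composite is obtained from the inclusion of $\Lambda$ into $H(\ell/p;Q_1)=\Lambda\otimes H_*(\Sph/p)$, so the second map is injective.

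By construction, $\phi/\tau$ followed by $\cK/\tau\to\kappa$ is $\partial$ followed by $H_*(\ell/p)\to\kappa$. It therefore suffices to compute $\partial$ on polynomials in the $t_i$. In the coaction on $t_m$, the only terms whose right hand factor has polynomial degree at most one are $t_m\otimes1$ and $1\otimes t_m$. Hence $\partial$ agrees with $\partial/\partial t_{n+1}$ on these polynomials.
\end{proof}

We write $\mathbb DX$ for the dual of a finite spectrum $X$, and we set $T_n=\nu(\mathbb DB_n\otimes F\otimes\mathbb DF)$.

\begin{proposition}\label{prop:twostep}
There is a constant $c_1$, and for each $n\ge1$ a cofiber sequence $R_n\to\nu B_n\to W_n$, with the following properties.
\begin{enumerate}
\item $W_n$ is an extension of two $\nu\ell$-modules.
\item $L\otimes R_n\otimes T_n\otimes M_a/\tau^b$ is $(q,|t_{n+1}|-c_1)$-connective for all $a,b\ge1$.
\end{enumerate}
\end{proposition}

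\begin{proof}
Since $B_n\to\ell$ is injective on homology, $\nu B_n\to\nu\ell\to\nu(\ell/B_n)$ is a cofiber sequence. Let $R_n=\Sigma^{-1}\fib(\phi)$, and let $W_n$ be the cofiber of the composite $R_n\to\Sigma^{-1}\nu(\ell/B_n)\to\nu B_n$. Then there is a cofiber sequence $\Sigma^{-1}\Sigma^{h,0}\cK\to W_n\to\nu\ell$, which proves (1).

The kernel of the map in Lemma \ref{lem:derivative} is spanned by monomials involving some $t_i$ with $i\ge n+2$. It lies in degrees $\ge|t_{n+2}|\ge ph$. The cokernel is spanned by the multiples of $t_{n+1}^{p-1}$ in $\Sigma^h\Lambda$, so it also lies in degrees $\ge ph$. Each desuspension lowers $k-qs$ by $q+1$, and hence $\kappa\otimes R_n$ is $(q,ph-2q-2)$-connective.

The Margolis homology of $\mathbb DB_n$ lies in degrees $\ge-h$. Set $Y=R_n\otimes\nu(\mathbb DB_n\otimes\mathbb DF)$. By (K1), $\kappa\otimes Y$ is $(q,N)$-connective for
\[N=(p-1)h-2q-2-\dim F.\]
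The object $L\otimes\cK/(\tau,\tp)$ is equivalent to $L\otimes\nu\ell/(\tau,\tp)$, so $Y$ satisfies the hypothesis of Lemma \ref{lem:margolis}. Thus $L\otimes R_n\otimes T_n/(\tau,\tp)$ is $(q,N)$-connective. Lemma \ref{lem:uniform} gives (2) with $c_1=2q+3+\dim F$.
\end{proof}

\subsection{Adams operations and traces}
Let $\overline{\BP}$ be the cofiber of the unit of $\BP$, and let $I=\fib(\one\to\nu\BP)\simeq\Sigma^{-1}\nu\overline{\BP}$. Since $\ell$ is complex-orientable, $I\otimes W\to W$ is null for every $\nu\ell$-module $W$. Proposition \ref{prop:twostep}(1) then implies that
\begin{equation}\label{eq:null}
I^{\otimes2}\otimes W_n\to W_n\quad\text{is null.}
\end{equation}
The next lemma is a variant of Burklund's torsion bound for the Adams--Novikov $E_2$-page \cite[Proposition 2.5]{big}.

\begin{lemma}\label{lem:adams}
Let $y\in\pi_{k,s}M_a$, and let $w$ be the integer with $2w\in\{k+1,k+2\}$. Then $((p+1)^w-1)y$ lifts to $\pi_{k,s}(I^{\otimes2}\otimes M_a)$.
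\end{lemma}

\begin{proof}
Set $g=p+1$. The stable Adams operation $\psi=\psi^g$ is a unital self-map of $\BP$ acting on $\pi_{2i}$ by $g^i$ \cite{araki}. It induces a self-map of $I$ over $\one$, which we also call $\psi$.

Let $E$ be $\BP$ or $\BP\otimes\overline{\BP}$. Its homotopy is even and torsion-free, so a rational computation shows that $\psi$, acting diagonally, is multiplication by $g^i$ on $\pi_{2i}E$. We may $p$-complete $E$ without changing $\nu E\otimes M_a$. The Adams spectral sequence of $E$ collapses, so $\pi_{k,s}\nu E$ is then a subgroup of $\pi_kE$, and $\tp$ acts injectively. Hence $\pi_{k,s}(\nu\BP\otimes M_a)$ is a subquotient of $\pi_{k+1}\BP^\wedge_p$, and $\pi_{k,s}(\nu\BP\otimes I\otimes M_a)$ is a subquotient of $\pi_{k+2}(\BP\otimes\overline{\BP})^\wedge_p$. One of these two groups vanishes, and $\psi$ acts on the other by $g^w$.

Suppose $k$ is odd. The image of $y$ in the first group is fixed by $\psi$, so it is killed by $g^w-1$. Thus $(g^w-1)y$ lifts to $I\otimes M_a$. It lifts further because the second group vanishes.

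Suppose $k$ is even. Then $y$ has a lift $y'\in\pi_{k,s}(I\otimes M_a)$. The class $g^wy'-\psi y'$ lifts $(g^w-1)y$ and maps to zero in the second group, so it lifts to $I^{\otimes2}\otimes M_a$.
\end{proof}

\begin{theorem}\label{thm:orders}
There is a constant $c$ such that $p^j\cdot\Fil^s\pi_k\Sph=0$ whenever $k\ge1$, $s\ge k/|v_2|+c$ and $j\ge2\log_pk+c$.
\end{theorem}

\begin{proof}
Let $s\ge k/|v_2|+c_0$, with $c_0\ge0$ as in Proposition \ref{prop:fiberline}, and let $z\in\Fil^s\pi_k\Sph$. A lift of $z$ to $\pi_{k,s}\one$ is killed by some $\tp^a$, because $\pi_{k,s+a}\one=0$ for $a\gg0$. It therefore lifts to a class $y\in\pi_{k,s}M_a$. Set $y_1=((p+1)^w-1)y$, with $w$ as in Lemma \ref{lem:adams}.

Let $n\ge1$ be minimal with $|t_{n+1}|-c_1>k$, so that $n\le\log_pk+O(1)$. Coevaluation and evaluation for $B_n\otimes F$ give maps
\begin{equation}\label{eq:trace}
\one\to\nu B_n\otimes T_n\to\one.
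\end{equation}
By (\ref{eq:euler}), their composite is multiplication by $p^n\chi(F)$.

By Lemma \ref{lem:adams} and (\ref{eq:null}), the image of $y_1$ in $\pi_{k,s}(\nu B_n\otimes T_n\otimes M_a)$ vanishes in $W_n\otimes T_n\otimes M_a$. It thus lifts to $R_n\otimes T_n\otimes M_a$. Since $k-qs\le k<|t_{n+1}|-c_1$, Proposition \ref{prop:twostep}(2) shows that this lift vanishes after tensoring with $L/\tau^b$, for every $b$. Applying the second map in (\ref{eq:trace}), we find that $y_2=p^n\chi(F)y_1$ maps to zero in $\pi_{k,s}(L\otimes M_a/\tau^b)$.

The image of $y_2$ in $M_a/\tau^b$ therefore lifts to $Z\otimes M_a/\tau^b$, and it is killed by $\tau^{c_0}$ by Proposition \ref{prop:fiberline}. So $\tau^{c_0}y_2$ is divisible by $\tau^b$ for every $b$. Mapping to $\one$ and inverting $\tau$, we see that
\[p^n\chi(F)\big((p+1)^w-1\big)z\]
has arbitrarily large Adams filtration, and hence is zero. The $p$-adic valuation of $(p+1)^w-1$ is at most $2+\log_pw$, so that of the whole coefficient is at most $2\log_pk+O(1)$.
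\end{proof}

\section{The cokernel of \texorpdfstring{$J$}{J}}\label{sec:4}

In this section, we prove the bound on $\Gamma_p(k)$. We begin by recording that $\cJ_k$ lies near the top of the Adams spectral sequence, so that it may be split off without loss of filtration.

\subsection{Connective covers and the image of \texorpdfstring{$J$}{J}}
Stong \cite{stong} and Singer \cite{singer} computed the cohomology of the connective covers of $\BO$ and $\mathrm{BU}$. In a range exponential in the connectivity, it is generated as an algebra over the Steenrod algebra by classes in the lowest degrees. We need the following consequence, where for odd $p$ we use that $\BO$ is a retract of $\mathrm{BU}$.

\begin{theorem}[Stong, Singer]\label{thm:stong}
The following maps are zero on reduced homology in degrees less than $p^{i/q-2}$:
\begin{enumerate}
\item $\BO\langle i+1\rangle\to\BO\langle i\rangle$, for $p=2$ and $i\equiv0,1,2,4\pmod8$;
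\item $\BO\langle i+q\rangle\to\BO\langle i\rangle$, for $p>2$.
\end{enumerate}
\end{theorem}

The next argument is due to Stolz \cite[Section 12]{stolz}; see also \cite[Section 10]{bhs}. We include it because we need it with no restriction on $m$.

\begin{lemma}\label{lem:stolz}
Let $k\ge2$ and $m\ge1$. Every element of the kernel of $\pi_m\Sph\to\pi_m\MO\langle k\rangle$ has Adams filtration at least $k/q-\log_p(m+1)-5$.
\end{lemma}

\begin{proof}
Let $N_i$ be the $(m+1)$-skeleton of a minimal cell structure on $\MO\langle i\rangle/\Sph$. By the Thom isomorphism, $H_*N_i$ is the reduced homology of $\BO\langle i\rangle$ in degrees $\le m+1$. The suspension of an element of the kernel factors as
\[\Sph^{m+1}\to N_k\to N_{k-1}\to\cdots\to N_2\to\Sph^1.\]
Each map in Theorem \ref{thm:stong} with $i/q-2>\log_p(m+1)$ induces a map of these skeleta that is zero on homology. The composite contains at least $k/q-\log_p(m+1)-5$ such maps in succession.
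\end{proof}

At $p=2$, we take the $\mu$-family to consist of the classes $\mu_{8i+1}$ and $\eta\mu_{8i+1}$ constructed from $\eta$ with the $i$-th iterate of $v$. These have Adams filtration at least $4i$. We let $\cN_k$ be the kernel of $\pi_k\Sph\to\pi_kL_{\mathrm K(1)}\Sph$. By the work of Adams \cite{adamsj}, the Adams conjecture, and Bousfield's computation of the $K$-local sphere \cite{bousfield}, we have
\begin{equation}\label{eq:split}
\pi_k\Sph=\cJ_k\oplus\cN_k\qquad(k\ge2).
\end{equation}
The image of $J$ in $\pi_k\Sph$ maps to zero in $\pi_k\MO\langle k\rangle$, so Lemma \ref{lem:stolz} gives the following.

\begin{corollary}\label{cor:jhigh}
If $k\ge2$ and $s\le\sigma(k):=k/q-\log_p(k+1)-5$, then $\cJ_k\subset\Fil^s\pi_k\Sph$. In particular, the projection onto $\cN_k$ preserves $\Fil^s\pi_k\Sph$.
\end{corollary}

\subsection{Dividing by \texorpdfstring{$p$}{p}}

\begin{proposition}\label{prop:divide}
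There is a constant $c$ such that, if $k\ge2$ and $k/|v_2|+c\le s\le\sigma(k)$, then
\[\cN_k\cap\Fil^s\pi_k\Sph\subset p\cdot(\cN_k\cap\Fil^{s-c}\pi_k\Sph).\]
\end{proposition}

\begin{proof}
Take $c=r+c_0+1$, with $r$ as in Theorem \ref{thm:moore} and $c_0$ as in Proposition \ref{prop:fiberline}. Let $z\in\cN_k$ have a lift $\tilde z\in\pi_{k,s}\one$, and let $\bar z$ be the image of $\tilde z$ in $\pi_{k,s}(\one/\tp)$. By Lemma \ref{lem:telescope} and Theorem \ref{thm:moore}(2), the image of $\bar z$ in $L/\tp$ is $\tau$-power torsion. It is killed by $\tau^r$ by Theorem \ref{thm:moore}(3). Hence $\tau^r\bar z$ lifts to
\[\pi_{k,s-r}(Z/\tp)=\pi_{k-1,s-r}(Z\otimes M_1),\]
and Proposition \ref{prop:fiberline} gives $\tau^{r+c_0}\bar z=0$.

It follows that $\tau^{r+c_0}\tilde z$ is $\tp$ times a class in $\pi_{k,s-c}\one$. So $z=pz_1$ with $z_1\in\Fil^{s-c}\pi_k\Sph$. By (\ref{eq:split}) and Corollary \ref{cor:jhigh}, we may replace $z_1$ with its projection to $\cN_k$.
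\end{proof}

\begin{theorem}\label{thm:main}
There is a constant $C_p$ such that $\Gamma_p(k)\le k/|v_2|+C_p\log k$ for all $k\ge2$.
\end{theorem}

\begin{proof}
Let $c$ be an integer large enough for both Theorem \ref{thm:orders} and Proposition \ref{prop:divide}, and set
\[j=\lceil2\log_pk\rceil+c,\qquad s=\lceil k/|v_2|\rceil+c(j+1).\]
Since $q<|v_2|$, we have $s\le\sigma(k)$ for all but finitely many $k$. The exceptions may be absorbed into $C_p$, so we assume this inequality.

Let $x\in\Fil^s\pi_k\Sph$, and let $z$ be its projection to $\cN_k$. Then $z\in\Fil^s\pi_k\Sph$ by Corollary \ref{cor:jhigh}. Applying Proposition \ref{prop:divide} $j$ times gives $z=p^jz'$ with $z'\in\Fil^{s-cj}\pi_k\Sph$. As $s-cj\ge k/|v_2|+c$, Theorem \ref{thm:orders} shows that $z=0$. Thus $x\in\cJ_k$, and $\Gamma_p(k)<s$.
\end{proof}

\begin{remark}
One may use Burklund's sublinear bound on the torsion exponent of $\pi_k\Sph$ \cite[Theorem 1.1]{big} in place of Theorem \ref{thm:orders}. This gives the same slope, with error $o(k)$. The purpose of Section \ref{sec:3} is to make the error logarithmic.
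\end{remark}

The lower bound comes from the classical $\beta$-family.

\begin{proposition}\label{prop:sharp}
If $p\ge5$ and $t\ge1$, then $\Gamma_p(t|v_2|-2p)\ge t$.
\end{proposition}

\begin{proof}
L. Smith \cite{smith} constructed a self-map $\beta$ of $V(1)$ of degree $|v_2|$ and showed that the composite
\[\beta_t:\Sph^{t|v_2|}\to\Sigma^{t|v_2|}V(1)\xrightarrow{\beta^t}V(1)\to\Sph^{2p}\]
is nonzero. The map $\beta$ is zero on homology for degree reasons, so $\beta_t$ has Adams filtration at least $t$. Since $V(1)$ is $\mathrm K(1)$-acyclic, $\beta_t$ lies in $\cN_*$, and hence not in $\cJ_*$.
\end{proof}

\section{Highly connected manifolds}\label{sec:5}

In this section, we work integrally and carry out Stolz's strategy with the bound of Theorem \ref{thm:main}. Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation.

\subsection{The unit of \texorpdfstring{$\MO\langle k\rangle$}{MO<k>}}

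\begin{proposition}\label{prop:localkernel}
For each prime $p$ there is a constant $C'_p$ such that, if $2\le k\le m\le(p+1)k-C'_p\log k$, then the kernel of $\pi_m\Sph_{(p)}\to\pi_m\MO\langle k\rangle_{(p)}$ is the $p$-primary image of $J$.
\end{proposition}

\begin{proof}
By enlarging $C'_p$, we may assume that $k\ge4$. The kernel contains the image of $J$, because every map $S^{m+1}\to\BO$ lifts to $\BO\langle k\rangle$. Since $|v_2|=q(p+1)$, for $C'_p$ large the hypothesis gives
\[\frac kq-\log_p(m+1)-5>\frac m{|v_2|}+C_p\log m.\]
By Lemma \ref{lem:stolz} and Theorem \ref{thm:main}, the kernel is contained in $\cJ_m$. At $p=2$, the $\mu$-family is detected in $\pi_*\mathrm{KO}$ \cite{adamsj}. The unit of $\mathrm{KO}$ factors through $\mathrm{MSpin}=\MO\langle4\rangle$, so no element of $\cJ_m$ outside the image of $J$ lies in the kernel.
\end{proof}

We have no control on how $C'_p$ depends on $p$. For the integral statement, we therefore use Gonz\'alez's bound at large primes.

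\begin{theorem}\label{thm:kernel}
There is a constant $C$ such that, if $2\le k\le m\le3k-C\log k$, then the kernel of $\pi_m\Sph\to\pi_m\MO\langle k\rangle$ is the image of $J$.
\end{theorem}

\begin{proof}
By enlarging $C$, we may assume that $k$ is as large as we like. Proposition \ref{prop:localkernel} handles $p=2,3,5$, so let $p\ge7$. The first $p$-primary element outside the image of $J$ is $\beta_1$, in the stem $2p^2-2p-2\ge p^2$. We may thus assume that $p^2\le3k$, so that $q\le4\sqrt k$.

For $p\ge7$ we have $3(2p-1)/(p^2-p-1)\le39/41$. Hence (\ref{eq:gonzalez}) gives
\[\frac kq-\Gamma_p(m)\ge\frac2{41}\cdot\frac kq-O(\log k)\ge\frac{\sqrt k}{82}-O(\log k),\]
uniformly in $p$. For large $k$ this exceeds $\log_p(m+1)+5$, and Lemma \ref{lem:stolz} shows that the $p$-primary kernel lies in the image of $J$. The reverse inclusion holds as before.
\end{proof}

\subsection{Boundaries and inertia groups}
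The inertia group of a closed $m$-manifold $M$ is the group of homotopy spheres $\Sigma\in\Theta_m$ for which $M\#\Sigma$ is diffeomorphic to $M$.

\begin{corollary}\label{cor:manifolds}
There is a constant $C$ with the following property. Let $2\le k\le m\le3k-C\log k$, and let $\Sigma$ be a homotopy $m$-sphere. Suppose that either
\begin{enumerate}
\item $\Sigma$ bounds a $(k-1)$-connected manifold, or
\item $\Sigma$ lies in the inertia group of a closed $(k-1)$-connected manifold.
\end{enumerate}
Then $\Sigma\in\mathrm{bP}_{m+1}$. If $m$ is even, then $\Sigma$ is diffeomorphic to $S^m$.
\end{corollary}

\begin{proof}
Take $C$ as in Theorem \ref{thm:kernel}, and large enough to force $k\ge5$. The fiber of $\BO\langle k\rangle\to\mathrm{BSO}$ is connected and has homotopy only in degrees $\le k-2$. By obstruction theory, the stable normal bundle of an oriented $(k-1)$-connected manifold therefore has a unique lift to $\BO\langle k\rangle$. So a closed $(k-1)$-connected $m$-manifold $M$ has a class $[M]\in\pi_m\MO\langle k\rangle$. This class is a diffeomorphism invariant, is additive under connected sum, and vanishes if $M$ bounds a $(k-1)$-connected manifold.

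In both cases we conclude that $[\Sigma]=0$. By uniqueness of the lift, $[\Sigma]$ is the image of the framed bordism class of $\Sigma$, for any stable framing. Theorem \ref{thm:kernel} shows that this framed class lies in the image of $J$. By Kervaire--Milnor \cite{km}, the kernel of $\Theta_m\to\pi_m\Sph/\mathrm{im}\,J$ is $\mathrm{bP}_{m+1}$, and this group vanishes when $m$ is even.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adamsper} J. F. Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. 62 (1966).

\bibitem{adamsj} J. F. Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966).

\bibitem{araki} S. Araki, \emph{Typical formal groups in complex cobordism and $K$-theory}, Kinokuniya, Tokyo, 1973.

\bibitem{bousfield} A. K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology 18 (1979).

\bibitem{big} R. Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A. Senger, arXiv:2203.00670.

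\bibitem{bhs} R. Burklund, J. Hahn, and A. Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023), arXiv:1910.14116.

\bibitem{inertia} R. Burklund, J. Hahn, and A. Senger, \emph{Inertia groups in the metastable range}, arXiv preprint, 2020.

\bibitem{carrick} C. Carrick, \emph{Chromatic defect, Wood's theorem, and higher real $K$-theories}, arXiv preprint, 2024.

\bibitem{dm} D. M. Davis and M. Mahowald, \emph{The image of the stable $J$-homomorphism}, Topology 28 (1989).

\bibitem{gjm} P. G. Goerss, J. D. S. Jones, and M. E. Mahowald, \emph{Some generalized Brown--Gitler spectra}, Trans. Amer. Math. Soc. 294 (1986).

\bibitem{gonzalez} J. Gonz\'alez, \emph{A vanishing line in the $BP\langle1\rangle$-based Adams spectral sequence}, Topology 39 (2000).

\bibitem{hps} M. J. Hopkins, J. H. Palmieri, and J. H. Smith, \emph{Vanishing lines in generalized Adams spectral sequences are generic}, Geom. Topol. 3 (1999).

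\bibitem{hs} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory. II}, Ann. of Math. 148 (1998).

\bibitem{km} M. A. Kervaire and J. W. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. 77 (1963).

\bibitem{krause} A. Krause, \emph{Periodicity in motivic homotopy theory and over $BP_*BP$}, Ph.D. thesis, Universit\"at Bonn, 2018.

\bibitem{mahowaldbo} M. Mahowald, \emph{$bo$-resolutions}, Pacific J. Math. 92 (1981).

\bibitem{mahowaldj} M. Mahowald, \emph{The image of $J$ in the EHP sequence}, Ann. of Math. 116 (1982).

\bibitem{miller} H. R. Miller, \emph{On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space}, J. Pure Appl. Algebra 20 (1981).

\bibitem{mw} H. Miller and C. Wilkerson, \emph{Vanishing lines for modules over the Steenrod algebra}, J. Pure Appl. Algebra 22 (1981).

\bibitem{palmieri} J. H. Palmieri, \emph{Stable homotopy over the Steenrod algebra}, Mem. Amer. Math. Soc. 151 (2001).

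\bibitem{piotr} P. Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023), arXiv:1803.01804.

\bibitem{ravorange} D. C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton University Press, 1992.

\bibitem{singer} W. M. Singer, \emph{Connective fiberings over $BU$ and $U$}, Topology 7 (1968).

\bibitem{smith} L. Smith, \emph{On realizing complex bordism modules. Applications to the stable homotopy of spheres}, Amer. J. Math. 92 (1970).

\bibitem{stolz} S. Stolz, \emph{Hochzusammenh\"angende Mannigfaltigkeiten und ihre R\"ander}, Lecture Notes in Math. 1116, Springer, 1985.

\bibitem{stong} R. E. Stong, \emph{Determination of $H^*(BO(k,\dots,\infty),Z_2)$ and $H^*(BU(k,\dots,\infty),Z_2)$}, Trans. Amer. Math. Soc. 107 (1963).

\end{thebibliography}
\end{document}
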